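\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A Schwarz lemma for Schr\"odinger maps]
{A Schwarz lemma for Schr\"odinger maps: blow-up or scattering of radial solutions in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of arbitrary size of the energy-supercritical Schr\"odinger map equation into the hyperbolic plane,
\begin{equation*}
\partial_ts=s\times_-\Delta_xs,\qquad s:I\times\R^d\to\HH^2.
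\end{equation*}
For $d\geq8$ every smooth radial solution satisfies $|\nabla s(t,x)|\leq C_d/|x|$ when $[t-|x|^2,t+|x|^2]\subseteq I$, and the best constant $C_d$ tends to $2$ as $d\to\infty$. Data that violate this inequality at a single point blow up in finite time. For large $d$ we prove that every radial solution with $H^\infty$ data either blows up in finite time or scatters in all Sobolev spaces. No bound on a critical norm is assumed.
\end{abstract}
\maketitle\tableofcontents

\section{Introduction}\label{intro}

Let $\HH^2=\{y\in\R^3:y_3^2-y_1^2-y_2^2=1,\ y_3>0\}$ be the hyperbolic plane, and let $v\times_-w=\mathrm{diag}(1,1,-1)(v\times w)$. The subject of this paper is the initial-value problem
\begin{equation}\label{SM}
\begin{cases}
&\partial_ts=s\times_-\Delta_xs\ \text{ on }I\times\R^d;\\
&s(0)=s_0,
\end{cases}
\end{equation}
for maps $s$ with values in $\HH^2$. We measure $|\nabla s|$ in the hyperbolic metric, and call $s$ radial if it depends only on $t$ and $r=|x|$. The critical Sobolev space is $\dot H^{d/2}$, so the conserved energy $\int|\nabla s|^2\,dx$ is supercritical when $d\geq3$.

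Let $Q=(0,0,1)$, $H^\infty=\bigcap_\sigma H^\sigma(\R^d)$, and
\begin{equation*}
H^\infty_Q=\{f:\R^d\to\HH^2:f-Q\in H^\infty\},
\end{equation*}
with the induced topology. We use the local theory in the following form. Each $s_0\in H^\infty_Q$ has a unique maximal solution $s\in C((T_-,T_+):H^\infty_Q)$, and if $T_+<\infty$ then some Sobolev norm of $s-Q$ is unbounded on $[0,T_+)$. See \cite{DiWa}, \cite{Mc}, \cite{KLPST}; results stated for compact targets apply after passing to a compact quotient of $\HH^2$. By uniqueness, radial data give radial solutions.

Our first theorem is a scale-invariant pointwise bound which does not depend on the solution.

\begin{theorem}\label{Main1}
(a) Assume $d\geq8$. There is a smallest constant $C_d<\infty$ such that every smooth radial solution $s:I\times\R^d\to\HH^2$ of the equation in \eqref{SM} satisfies
\begin{equation}\label{schwarz}
|x|\,|\nabla s(t,x)|\leq C_d\quad\text{whenever }[t-|x|^2,t+|x|^2]\subseteq I.
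\end{equation}
Moreover, $C_d\geq2$ and $\lim_{d\to\infty}C_d=2$.

(b) If $s_0\in H^\infty_Q$ is radial and $|x_0|\,|\nabla s_0(x_0)|>C_d$ for some $x_0$, then
\begin{equation*}
\min(T_+,|T_-|)\leq|x_0|^2.
\end{equation*}
If, in addition, $s_0$ takes values in a geodesic, then $T_+=|T_-|\leq|x_0|^2$.
\end{theorem}

For example, if $\varphi\in C^\infty_0(\R^d)$ is real, radial and not zero, then the solution with data $(\sinh L\varphi,0,\cosh L\varphi)$ blows up in both time directions for all large $L$. Our second theorem describes all the radial solutions that do not blow up.

\begin{theorem}\label{Main2}
There is an absolute constant $d_0$ such that the following holds for $d\geq d_0$.

(a) If $s_0\in H^\infty_Q$ is radial, then either $T_+<\infty$, or there is $\phi_+\in H^\infty$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\big(\|(s_1+is_2)(t)-e^{it\Delta}\phi_+\|_{H^\sigma}+\|s_3(t)-1\|_{H^\sigma}\big)=0\quad\text{for all }\sigma\geq0.
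\end{equation}

(b) The radial data with $T_+=\infty$ form an open subset of the radial maps in $H^\infty_Q$.
\end{theorem}

In this class there are therefore no solitons or breathers, and no blow-up in infinite time. The data on the boundary of the scattering region blow up in finite time. We have not computed $d_0$. Both the radial symmetry and the sign of the curvature are essential to our proofs, which say nothing about the target $\mathbb{S}^2$ or about the large-data conjectures in dimension $2$.

For small data the global theory of Schr\"odinger maps is well developed. For the target $\mathbb{S}^2$, Ionescu and Kenig \cite{IoKe} and Bejenaru \cite{Be} proved global well-posedness in the critical Besov space for $d\geq3$. Bejenaru, Ionescu, Kenig, and Tataru \cite{BIKT} reached the critical Sobolev space for $d\geq2$. The large-data theory has mostly concerned $d=2$. There one has scattering for radial maps into $\mathbb{S}^2$ \cite{GuKo} and for equivariant maps into $\HH^2$ \cite{BIKT2}, a continuation criterion without symmetry \cite{DoSm}, and blow-up by concentration of a harmonic sphere \cite{MRR}, \cite{Pe}. Q.~Ding \cite{Di} found explicit maps from $\R^2$ to $\HH^2$ that blow up, but these lie in no Sobolev space.

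The hyperbolic plane carries no harmonic spheres and is usually regarded as the defocusing target. Defocusing supercritical Schr\"odinger equations of power type are known to have special solutions that blow up \cite{MRRS}, \cite{BCGS}. Theorem \ref{Main1} says that for \eqref{SM} \emph{every} radial solution that is large in the sense of \eqref{schwarz} does so. The scattering theorems for supercritical equations closest to Theorem \ref{Main2} are those of Kenig and Merle \cite{KeMe}, Killip and Visan \cite{KiVi}, and Duyckaerts, Kenig, and Merle \cite{DKM}. They assume that the critical Sobolev norm stays bounded. Here a critical bound is deduced from the existence of the solution.

The reason for \eqref{schwarz} is visible after stereographic projection. The function $u=(s_1+is_2)/(1+s_3)$ takes values in the unit disc, $|\nabla s|=2|\nabla u|/(1-|u|^2)$, and \eqref{SM} becomes
\begin{equation}\label{ueq}
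(i\partial_t+\Delta_x)u=-\frac{2\overline u}{1-|u|^2}\sum_{j=1}^d(\partial_{x_j}u)^2.
\end{equation}
Throughout the paper $m=d-1$. For radial $u$ and large $d$, the leading part of \eqref{ueq} is $i\partial_tu+(m/r)\partial_ru=0$. This is the Cauchy--Riemann equation in the variable $r^2/2+imt$, which ranges over a half-plane. For a holomorphic map of this variable the Schwarz--Pick lemma gives exactly $r|\nabla s|\leq2$.

To make use of this observation we pass to the equation for the derivative of $s$ in a parallel frame, as in \cite{ChShUh} and \cite{GuKo}. That equation contains a nonlocal potential, whose importance for the sign in virial identities was observed by Gustafson and Koo \cite{GuKo}. We test its momentum identity against an inward vector field that is singular at the origin. The curvature then contributes a coercive quartic term, which absorbs all the errors, as in Ahlfors' form of the Schwarz lemma \cite{Ah} and in the test function method \cite{MiPo}. The constant we obtain is independent of $d$. For large $d$ this makes the usual outward Morawetz identity coercive, which leads to a Liouville theorem.

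The passage from the Liouville theorem to scattering combines known devices. These are the compactness and rigidity scheme of \cite{KeMe}, the doubling argument of Pol\'a\v cik, Quittner, and Souplet \cite{PQS}, and the use of a Duhamel formula with no free term to gain decay, as in \cite{KiVi}.

Section \ref{notation} contains the gauge transformation and the basic identities. In section \ref{proof} we deduce both theorems from the results of the last three sections. These results are the pointwise estimate (section \ref{pointwise}), some weighted dyadic estimates (section \ref{dyadic}), and the Liouville theorem (section \ref{liouville}).

\section{Notation and preliminary lemmas}\label{notation}

We assume $d\geq8$, and write $\la x\ra=(1+|x|^2)^{1/2}$, $B_R=\{|x|\leq R\}$, and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^d)}$. Implicit constants may depend on $d$, except in section \ref{pointwise}.

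A \emph{radial field} is a function $f:\R^d\to\C^d$ of the form $f(x)=f_0(|x|)x/|x|$. Radial fields and radial functions satisfy the radial Sobolev inequalities
\begin{equation}\label{strauss}
|x|^m|f(x)|^2\lesssim\|f\|_2\|\nabla f\|_2,\qquad |x|\,|f(x)|\lesssim\|f\|_{H^d}.
\end{equation}
For a radial field $f$ we define
\begin{equation}\label{defN}
V(f)(x)=\frac{|f(x)|^2}{2}-m\int_1^\infty|f(\mu x)|^2\,\frac{d\mu}{\mu},\qquad\NN(f)=V(f)f.
\end{equation}
Minkowski's inequality gives $\|V(f)\|_p\lesssim\|f\|_{2p}^2$ for $1\leq p<\infty$. If $|f|\leq\delta/|x|$ then $|V(f)|\lesssim\delta^2/|x|^2$. For smooth $f$, differentiation gives
\begin{equation}\label{divV}
\nabla\big(V(f)+|f|^2/2\big)=\sum_{j=1}^d\partial_j(\overline{f_j}f).
\end{equation}
Thus $V(f)$ is obtained from the products $\overline{f_j}f_l$ by Fourier multipliers of order zero. In particular, $\NN$ is locally Lipschitz on the radial fields in $H^d$, and
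\begin{equation}\label{tame}
\|\NN(f)\|_{H^\sigma}\lesssim_\sigma\|f\|_{H^d}^2\|f\|_{H^\sigma}\quad\text{for }\sigma\geq d.
\end{equation}

The letters $J,K$ denote numbers in $2^\Z$. Let $P_{\leq K}$ be the multiplier $\eta(\xi/K)$, where $\eta$ is smooth, radial, supported in $B_2$, and equal to $1$ in $B_1$. Let $P_K=P_{\leq K}-P_{\leq K/2}$ and $P_{>K}=1-P_{\leq K}$. Our main dyadic norms are
\begin{equation*}
\|f\|_{X_K}=\|\la Kx\ra^{-2/3}P_Kf\|_2,\qquad\|F\|_{Y_K}=K^{-2}\|\la Kx\ra^{7/6}P_KF\|_2.
\end{equation*}
Bernstein's inequality holds with these weights. It gives, for $R>0$ and $j=0,1,2$,
\begin{equation}\label{bern}
\|\nabla^jP_Kf\|_{L^2(B_R)}\lesssim K^j\min\big((KR)^{2/3},(KR)^{d/2}\big)\|f\|_{X_K}.
\end{equation}

We also use the smoothing estimate of Kato and Yajima \cite{KaYa}: if $(i\partial_t+\Delta)f=F$ on $[T,T']\times\R^d$, then
\begin{equation}\label{kato}
\|f\|_{L^\infty_tL^2_x}+\||x|^{-1}f\|_{L^2_{t,x}}\lesssim\|f(T)\|_2+\||x|F\|_{L^2_{t,x}}.
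\end{equation}

The first lemma is the radial Hasimoto transformation.

\begin{lemma}\label{gauge}
Let $u$ be a smooth radial solution of \eqref{ueq} on $I\times\R^d$. Let $\theta(t,r)$ be a smooth real function with $\theta_r=2\Im(\overline uu_r)/(1-|u|^2)$, and let $q=2e^{i\theta}u_r/(1-|u|^2)$, so that $|q|=|\nabla s|$.

(a) There is a smooth real function $V$ such that
\begin{equation}\label{qeq}
iq_t+q_{rr}+\frac mrq_r-\frac m{r^2}q=Vq,\qquad V_r=\frac12\partial_r|q|^2+\frac mr|q|^2.
\end{equation}

(b) Assume $s\in C(I:H^\infty_Q)$, and normalize $\theta(t,\infty)=0$. Then $\psi=q\,x/|x|$ belongs to $C(I:H^\infty)$, the norm $\|\psi(t)\|_2$ is constant, and
\begin{equation}\label{psieq}
(i\partial_t+\Delta)\psi=\NN(\psi).
\end{equation}
If all the Sobolev norms of $\psi$ are bounded on $I$, then so are those of $u$ and $s-Q$. If $T_+<\infty$, then $\|\psi(t)\|_{H^d}$ is unbounded on $[0,T_+)$.
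\end{lemma}

\begin{proof}[Proof of Lemma \ref{gauge}]
For $\alpha\in\{t,r\}$ let $a_\alpha=2\Im(\overline u\partial_\alpha u)/(1-|u|^2)$. In the frame that represents $u_r$ by $q$, the covariant derivatives are $\partial_\alpha+i(a_\alpha-\partial_\alpha\theta)$. These are $\partial_r$ and $\partial_t+iV$, where $V=a_t-\partial_t\theta$. By \eqref{ueq}, $u_t$ is represented by $q_0=i(q_r+mq/r)$. The absence of torsion gives $(\partial_t+iV)q=\partial_rq_0$, which is the first equation in \eqref{qeq}. The second is
\begin{equation*}
V_r=\partial_ra_t-\partial_ta_r=\frac{4\Im(\overline{u_r}u_t)}{(1-|u|^2)^2}=\Im(\overline qq_0).
\end{equation*}

In part (b), $\nabla\theta\in C(I:H^\infty)$ and $\psi=2e^{i\theta}\nabla u/(1-|u|^2)$. Also $V\to0$ as $r\to\infty$, so $V=V(\psi)$. This gives \eqref{psieq}, and $\|\psi\|_2$ is conserved because $V$ is real. With $\zeta=e^{-i\theta}$,
\begin{equation}\label{recover}
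\nabla u=\tfrac12(1-|u|^2)\zeta\psi,\qquad\nabla\zeta=-i\zeta\Im(\overline u\zeta\psi).
\end{equation}
Since $|u|,|\zeta|\leq1$, repeated differentiation bounds the Sobolev norms of $\nabla u$ in terms of those of $\psi$. The integral of $s_3-1\geq2|u|^2$ is conserved, because \eqref{SM} is in divergence form. Finally,
\begin{equation*}
\mathrm{dist}(s,Q)\leq\int_0^\infty|q|\,dr\lesssim\|\psi\|_\infty+\|\psi\|_2,
\end{equation*}
so $1-|u|$ is bounded below. This proves the bounds on $u$ and $s-Q$. The last assertion follows from \eqref{tame}, Gronwall's inequality, and the local theory.
\end{proof}

Both \eqref{qeq} and \eqref{psieq} are invariant under the scaling $\psi\mapsto\lambda\psi(\lambda^2t,\lambda x)$. We record next the local mass and momentum identities.

\begin{lemma}\label{ident}
Assume that $v$ is smooth on $I\times[0,\infty)$ and
\begin{equation*}
iv_t+v_{rr}+(m/r)v_r-Wv=f\quad\text{for }r>0,
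\end{equation*}
where $W$ is real and $W_r,f=O(r^{-3})$ near $r=0$. Let $p=\Im(\overline vv_r)$. Then
\begin{equation}\label{mass}
\partial_t|v|^2=-2p_r-2mp/r+2\Im(\overline vf).
\end{equation}
If $g(t,r)$ is $r^\gamma$, $\gamma>4$, times a smooth function vanishing for large $r$, then
\begin{equation}\label{mom}
\begin{split}
\frac d{dt}\int_0^\infty gp\,dr=\int_0^\infty\Big\{&g_tp-2\Big(\frac{mg}r-g_r\Big)|v_r|^2-gW_r|v|^2+(Lg)|v|^2\\
&+g_r\Re(\overline vf)+2g\Re(\overline{v_r}f)\Big\}\,dr,
\end{split}
\end{equation}
where $Lg=\frac12[m(g_r/r)_r-g_{rrr}]$. For a solution $v=q$ of \eqref{qeq},
\begin{equation}\label{momq}
\begin{split}
\frac d{dt}\int_0^\infty gp\,dr=\int_0^\infty\Big\{&g_tp-2\Big(\frac{mg}r-g_r\Big)|q_r|^2-\Big(\frac{mg}r-\frac{g_r}4\Big)|q|^4\\
&+\Big(Lg+\frac{2mg}{r^3}\Big)|q|^2\Big\}\,dr.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ident}]
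The identity \eqref{mass} is immediate. Let $n=|v|^2$. Substituting the equation into $p_t=\partial_r\Im(\overline vv_t)-2\Im(\overline{v_r}v_t)$ gives
\begin{equation*}
p_t=\partial_r\Big[\frac{n_{rr}}2+\frac{mn_r}{2r}-2|v_r|^2-\Re(\overline vf)\Big]-\frac{2m}r|v_r|^2-W_rn+2\Re(\overline{v_r}f).
\end{equation*}
We multiply by $g$ and integrate by parts; there are no boundary terms since $\gamma>4$. For \eqref{momq} we take $f=0$ and $W=V+m/r^2$, and integrate the term $g|q|^2\partial_r|q|^2/2$ by parts.
\end{proof}

\section{Proofs of Theorems \ref{Main1} and \ref{Main2}}\label{proof}

We state here the four results from sections \ref{pointwise}--\ref{liouville} on which the argument rests.

\medskip
$\bullet$ (Proposition \ref{point}) There is an absolute constant $C_0$ such that, for all $d\geq8$ and all $q$ as in Lemma \ref{gauge}(a),
\begin{equation}\label{A1}
r|q(t,r)|\leq C_0\quad\text{whenever }[t-4r^2/m,t+4r^2/m]\subseteq I.
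\end{equation}

$\bullet$ (Lemmas \ref{linear} and \ref{regular}) For $0\leq S<S'\leq\infty$,
\begin{equation}\label{A2}
\Big\|\int_S^{S'}e^{i\ell\Delta}F(\ell)\,d\ell\Big\|_{X_K}\lesssim\la K^2S\ra^{-1/6}\sup_\ell\|F(\ell)\|_{Y_K}.
\end{equation}
If a radial field $\psi\in C([0,\infty):H^\infty)$ solves \eqref{psieq} and $|\psi|\leq C_0/|x|$, then there is $A<\infty$ such that
\begin{equation}\label{A3}
\|\psi(t)\|_{X_K}+\|\NN(\psi(t))\|_{Y_K}\leq AK^{1-d/2}\quad\text{for all }t\text{ and }K.
\end{equation}

$\bullet$ (Lemma \ref{small}) For each $\sigma\geq1$ there is $\delta(\sigma)>0$ with the following property. If a radial field $\psi\in C([T,T']:H^\infty)$ solves \eqref{psieq} and $|\psi|\leq\delta/|x|$ with $\delta\leq\delta(\sigma)$, then
\begin{equation}\label{A4}
\begin{split}
&\|\psi\|_{L^\infty_tH^\sigma}+\||x|^{-1}\psi\|_{L^2_{t,x}}\lesssim_\sigma\|\psi(T)\|_{H^\sigma},\\
&\|\psi-e^{i(t-T)\Delta}\psi(T)\|_{L^\infty_tH^\sigma}\lesssim_\sigma\delta^2\|\psi(T)\|_{H^\sigma}.
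\end{split}
\end{equation}

$\bullet$ (Proposition \ref{rigid}) Assume $d\geq d_0:=\max(9,2C_0^2)$. There is $\delta_0=\delta_0(d)>0$ such that $\Psi=0$ is the only radial field $\Psi\in C(\R:H^1_{loc})$ with the following three properties:

\begin{itemize}
\item[(i)] $|\Psi|\leq C_0/|x|$ for all $x\neq0$, and $|\Psi|\leq\delta_0/|x|$ for $|x|>2$;
\item[(ii)] $\Psi$ satisfies \eqref{A3} for some $A$, and for all $t$ and $K$
\begin{equation}\label{noin}
P_K\Psi(t)=-i\int_0^\infty e^{i\ell\Delta}P_K\NN(\Psi(t-\ell))\,d\ell;
\end{equation}
\item[(iii)] $\Psi$ satisfies \eqref{momq}, integrated in time, for $g=r^m\chi(r)$, where $\chi$ is any smooth compactly supported function that is constant near $0$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Main1}]
Since $m\geq4$, \eqref{A1} gives \eqref{schwarz} with $C_d\leq C_0$. The other assertions about $C_d$ are proved in Lemma \ref{sharp}. The first claim in part (b) is \eqref{schwarz} at $t=0$. If $s_0$ takes values in a geodesic, then this geodesic contains $Q$, and after a rotation $u(0)$ is real. Uniqueness gives $u(-t)=\overline{u(t)}$, so $T_+=|T_-|$.
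\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Assume $T_+=\infty$, and let $\psi$ be as in Lemma \ref{gauge}(b). In Steps 1--3 the constants may depend on $\psi$.

{\bf Step 1:} there is $t_0$ such that
\begin{equation}\label{everywhere}
|\psi(t,x)|\leq C_0/|x|\quad\text{for all }t\geq t_0\text{ and }x\neq0.
\end{equation}
For $|x|\leq\sqrt t$ this follows from \eqref{A1}. For the exterior region we use the quantity $\mathcal H=\|\nabla\psi\|_2^2+\|\psi\|_4^4/4$. Let $p=\Im(\overline qq_r)$. By \eqref{psieq} and \eqref{mass},
\begin{equation*}
\mathcal H'=\int_{\R^d}(-2V_r+\partial_r|q|^2)p\,dx=-2m\int_{\R^d}\frac{|q|^2p}{|x|}\,dx,
\end{equation*}
so $|\mathcal H'|\lesssim\mathcal H^{1/2}\||x|^{-1}|\psi|^3\|_2$. Let $t\geq1$. We bound $|x|^{-1}|\psi|^3$ by $C|x|^{-4}$ for $|x|\leq1$, which is square integrable since $d\geq9$. We bound it by $C|\psi|$ for $1\leq|x|\leq\sqrt t$. For $|x|\geq\sqrt t$, \eqref{strauss} bounds it by $Ct^{-d/2}\mathcal H^{1/2}|\psi|$. Therefore
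\begin{equation*}
|\mathcal H'|\lesssim\mathcal H^{1/2}+t^{-d/2}\mathcal H,
\end{equation*}
and $\mathcal H^{1/2}\lesssim t$. Another application of \eqref{strauss} gives $|x|^2|\psi|^2\lesssim t^{2-m/2}$ for $|x|\geq\sqrt t$, which proves \eqref{everywhere}.

We translate time so that $t_0=0$. Then \eqref{A3} holds. The bounds \eqref{everywhere} and \eqref{A3} are scale invariant. We use the first for $P_{\leq1}$, and the second together with \eqref{bern} for $P_K$, $K>1$. This gives
\begin{equation}\label{H2loc}
\sup_{t\geq0,\,\lambda>0}\|\lambda\psi(t,\lambda\,\cdot)\|_{H^2(B_R)}<\infty\quad\text{for every }R.
\end{equation}

{\bf Step 2:} we have
\begin{equation}\label{quiet}
\lim_{t\to\infty}\,\sup_x|x|\,|\psi(t,x)|=0.
\end{equation}
Fix $\delta\in(0,\delta_0]$. The $L^2$ norm of $\lambda\psi(t,\lambda\,\cdot)$ is $C\lambda^{1-d/2}$. By \eqref{H2loc} and the one-dimensional Sobolev inequality, $\lambda|q(t,\lambda)|\to0$ as $\lambda\to\infty$, uniformly in $t$. Let $\lambda(t)$ be the largest $r$ with $r|q(t,r)|\geq\delta$, and let $\lambda(t)=0$ if there is no such $r$. Then $\Lambda=\sup_t\lambda(t)$ is finite. We have to show that $\lambda(t)=0$ for all large $t$.

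Suppose that this fails. We claim that there are times $t_n\geq n+n\Lambda^2$ such that $\lambda_n=\lambda(t_n)>0$ and
\begin{equation}\label{double}
\lambda(t)\leq2\lambda_n\quad\text{for }|t-t_n|\leq n\lambda_n^2.
\end{equation}
To find $t_n$, start at any time larger than $n+3n\Lambda^2$ at which $\lambda>0$. If \eqref{double} fails there, move to a time that violates it, and repeat. Each move more than doubles $\lambda$. So the process stops, and the total displacement is at most $2n\Lambda^2$.

Let $\psi_n(t,x)=\lambda_n\psi(t_n+\lambda_n^2t,\lambda_nx)$. This is defined for $t\geq-T_n$, where $T_n=t_n/\lambda_n^2\to\infty$. By \eqref{H2loc}, $\psi_n$ is bounded in $L^\infty_tH^2_{loc}$. Since $|\NN(\psi_n)|\lesssim|x|^{-3}$, the derivative $\partial_t\psi_n$ is bounded in $L^\infty_tL^2_{loc}$. A subsequence therefore converges in $C_{loc}(\R:H^1_{loc})$ to a radial field $\Psi$, and the convergence is locally uniform for $x\neq0$. In particular,
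\begin{equation}\label{nonzero}
|\Psi(0,x)|\geq\delta\quad\text{for }|x|=1.
\end{equation}

Property (i) follows from \eqref{everywhere} and \eqref{double}. Property (iii) passes to the limit, because near $r=0$ the integrand on the right-hand side of \eqref{momq} is $O(r^{m-5})$, uniformly in $n$. By dominated convergence $\NN(\psi_n)\to\NN(\Psi)$ pointwise, so \eqref{A3} passes to the limit as well. To prove \eqref{noin} we write
\begin{equation*}
P_K\psi_n(t)=P_Ke^{i(t+T_n)\Delta}\psi_n(-T_n)-i\int_0^{t+T_n}e^{i\ell\Delta}P_K\NN(\psi_n(t-\ell))\,d\ell.
\end{equation*}
The first term is bounded by $C\Lambda\|e^{i(t_n+\lambda_n^2t)\Delta}\psi(0)\|_\infty$, which tends to $0$. By \eqref{A2} and \eqref{A3}, the part $\ell\geq S$ of the integral is $O(S^{-1/6})$ in $\la Kx\ra^{2/3}L^2$, uniformly in $n$. At each time $P_K\NN(\psi_n)$ converges pointwise and boundedly, and is bounded in $\la Kx\ra^{-7/6}L^2$. Hence it converges in $L^2$, and so does the part $\ell\leq S$ of the integral. This proves (ii).

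Thus $\Psi=0$, which contradicts \eqref{nonzero}. This proves \eqref{quiet}.

{\bf Step 3:} scattering. By \eqref{quiet} and \eqref{A4}, $\psi$ is bounded in every $H^\sigma$ on $[0,\infty)$, and $|x|^{-1}\psi\in L^2([0,\infty)\times\R^d)$. By Lemma \ref{gauge}, $u$ is bounded in every $H^\sigma$. The right-hand side $F$ of \eqref{ueq} satisfies $|F|\leq|u||\psi|^2$, so \eqref{strauss} gives
\begin{equation*}
|x||F|\leq(|x||u|)\,(|x||\psi|)\,|x|^{-1}|\psi|\lesssim|x|^{-1}|\psi|.
\end{equation*}
By \eqref{kato}, $e^{-it\Delta}u(t)$ converges in $L^2$ to a function $u_+$. By interpolation it converges in every $H^\sigma$. In particular, $\|u(t)\|_\infty\to0$. Since
\begin{equation*}
s_1+is_2=\frac{2u}{1-|u|^2},\qquad s_3-1=\frac{2|u|^2}{1-|u|^2},
\end{equation*}
we obtain \eqref{scat} with $\phi_+=2u_+$.

{\bf Step 4:} openness. Let $B=1+\sup_{t\geq0}\|\psi(t)\|_{H^d}$. Fix $\delta\leq\delta(d)$ with $\delta B$ sufficiently small, and then $T$ such that $|x||\psi|\leq\delta/4$ for $t\geq T$. Let $s_0'$ be radial and close to $s_0$, and let $\psi'$ be the corresponding field. The map $s_0\mapsto\psi(0)$ is continuous, and $\NN$ is locally Lipschitz in $H^d$. By Gronwall's inequality and Lemma \ref{gauge}(b), the solution $s'$ exists on $[0,T]$, and $\|\psi'(T)-\psi(T)\|_{H^d}$ is as small as we wish.

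On any interval $[T,T']$ on which $|x||\psi'|\leq\delta$, the bounds \eqref{strauss} and \eqref{A4} give
\begin{equation*}
|x||\psi'|\leq\delta/4+C\|\psi'(T)-\psi(T)\|_{H^d}+C\delta^2B\leq\delta/2.
\end{equation*}
By continuity, $|x||\psi'|\leq\delta$ for $t\geq T$ as long as $s'$ exists. Then $\psi'$ is bounded in $H^d$ by \eqref{A4}, and $s'$ exists for all positive times by Lemma \ref{gauge}(b).
\end{proof}

\section{The pointwise estimate}\label{pointwise}

In this section all constants are independent of $d\geq8$, and $q$ is as in Lemma \ref{gauge}(a). We use the time variable $\tau=mt$, and $\iint$ denotes integration with respect to $dr\,d\tau$. For $\kappa\in(0,1]$ we write $X\lesssim_\kappa Y$ if $X\leq C\kappa^{-C}Y$ with an absolute constant $C$.

We show first that a bound on $r|q|$ improves itself.

\begin{lemma}\label{improve}
Let $\kappa\in(0,1]$ and $M\geq1$. If $q$ is defined and $r|q|\leq M$ for $|\tau|\leq\kappa$ and $r\leq1+\kappa$, then
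\begin{equation}\label{imp}
\int_{1/2}^1|q_r(0,r)|^2\,dr\lesssim_\kappa M^2,\qquad|q(0,1)|^2\lesssim_\kappa M.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{improve}]
Let $D_j=\{|\tau|\leq j\kappa/3,\ 0\leq r\leq1+j\kappa/3\}$ for $j=1,2,3$. We use weights $g=r^\gamma\varphi^6$ with $\gamma\in\{9/2,13/2\}$. Here $\varphi(\tau,r)\in[0,1]$ is a smooth cutoff at scale $\kappa$ which is nonincreasing in $r$. Then $g_r\leq\gamma g/r$. Since $m\geq7$,
\begin{equation}\label{coercive}
\frac{mg}r-g_r\geq\frac m{14}\,\frac gr,\qquad\frac{mg}r-\frac{g_r}4\geq\frac m{14}\,\frac gr.
\end{equation}
The error terms carry the same single power of $m$:
\begin{equation}\label{errors}
|g_t|\lesssim_\kappa mr^\gamma\varphi^5,\qquad|Lg|+mg/r^3\lesssim_\kappa mr^{\gamma-3}\varphi^3.
\end{equation}

Take first $\gamma=9/2$, with $\varphi$ supported in $D_3$ and equal to $1$ on $D_2$. We integrate \eqref{momq} in time and divide by $m$. By \eqref{coercive} and \eqref{errors},
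\begin{equation*}
\iint(|q_r|^2+|q|^4)r^{7/2}\varphi^6\lesssim_\kappa\iint\big(|q||q_r|r^{9/2}\varphi^5+|q|^2r^{3/2}\varphi^3\big).
\end{equation*}
Since $r\leq2$, Young's inequality absorbs the first term on the right, at the cost of a multiple of the second. For the second term we have, for any $\epsilon>0$,
\begin{equation*}
|q|^2r^{3/2}\varphi^3\leq\epsilon|q|^4r^{7/2}\varphi^6+\epsilon^{-1}r^{-1/2},
\end{equation*}
and $r^{-1/2}$ is integrable on $D_3$. Therefore, with $h=|q_r|+|q|/r$,
\begin{equation}\label{level1}
\iint_{D_2}h^2r^{7/2}\lesssim_\kappa1.
\end{equation}
This bound does not involve $M$.

Next we differentiate \eqref{qeq}. The function $v=q_r$ satisfies the hypotheses of Lemma \ref{ident} with
\begin{equation*}
W=V-\frac{|q|^2}2,\qquad f=\frac{2m}{r^2}\Big(v-\frac qr\Big)+\frac{|q|^2}2v+V_rq.
\end{equation*}
We have $W_r=m|q|^2/r\geq0$, and $|f|\lesssim mM^2r^{-2}h$ on $D_3$. We apply \eqref{mom} with $\gamma=13/2$, and with $\varphi$ supported in $D_2$ and equal to $1$ on $D_1$. The term containing $W_r$ has a favorable sign and can be dropped. Thus
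\begin{equation*}
\iint|v_r|^2r^{11/2}\varphi^6\lesssim_\kappa M^2\iint_{D_2}\big(|v_r|\,h\,r^{9/2}\varphi^3+h^2r^{7/2}\big).
\end{equation*}
The Cauchy--Schwarz inequality and \eqref{level1} give
\begin{equation}\label{level2}
\iint_{D_1}|v_r|^2r^{11/2}\lesssim_\kappa M^4.
\end{equation}

Finally, let $D=D_1\cap\{r\geq1/4\}$. We multiply \eqref{mass} by a cutoff supported in $D$ and equal to $1$ on $\{0\}\times[1/2,1]$, and integrate over $\tau\leq0$. We do this first for $q$, for which the source term is zero, and then for $v=q_r$. By \eqref{level1} and \eqref{level2},
\begin{equation*}
\begin{split}
&\int_{1/2}^1|q(0,r)|^2\,dr\lesssim_\kappa\iint_D\big(|q|^2+|q||q_r|\big)\lesssim_\kappa1,\\
&\int_{1/2}^1|v(0,r)|^2\,dr\lesssim_\kappa\iint_D\big(|v|^2+|v||v_r|+|v||f|/m\big)\lesssim_\kappa M^2.
\end{split}
\end{equation*}
The second bound in \eqref{imp} follows from $|q(0,1)|^2\lesssim\|q\|^2+\|q\|\,\|q_r\|$, where the norms are taken in $L^2([1/2,1])$ at $\tau=0$.
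\end{proof}

\begin{proposition}\label{point}
The bound \eqref{A1} holds with an absolute constant $C_0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{point}]
By scaling and translation we may assume that $(t,r)=(0,1)$ and that $q$ is defined for $|\tau|\leq4$. For $j\geq0$ let
\begin{equation*}
R_j=2-2^{-j},\quad\mathcal C_j=\{|\tau|\leq R_j^2,\ 0<r\leq R_j\},\quad M_j=\max\big(1,\sup_{\mathcal C_j}r|q|\big).
\end{equation*}
The sequence $M_j$ is bounded, because $q$ is smooth. Let $\kappa=2^{-j-3}$ and $(\tau_0,r_0)\in\mathcal C_j$. The set $\{|\tau-\tau_0|\leq\kappa r_0^2,\ 0<r\leq(1+\kappa)r_0\}$ is contained in $\mathcal C_{j+1}$. Lemma \ref{improve}, rescaled to this set, gives
\begin{equation*}
M_j^2\leq C2^{Cj}M_{j+1}.
\end{equation*}
Hence $\log M_0\leq C\sum_{j<n}2^{-j}(1+j)+2^{-n}\log M_n$. We let $n\to\infty$.
\end{proof}

We determine now the behavior of the best constant.

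\begin{lemma}\label{sharp}
We have $C_d\geq2$ and $\lim_{d\to\infty}C_d=2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{sharp}]
Let $u_n$ be smooth radial solutions for $|t|\leq1$ in dimensions $d_n\to\infty$. For the upper bound it suffices to show that $\limsup|q_n(0,1)|\leq2$. After composing with automorphisms of the disc, we may assume $u_n(0,1)=0$.

In the variables $(\tau,r)$ the domains of the $u_n$ exhaust $\R\times(0,\infty)$. By \eqref{A1} and \eqref{imp}, on compact subsets $q_n$ is bounded and $\partial_rq_n$ is bounded in $L^\infty_\tau L^2_r$. The hyperbolic lengths of $\partial_ru_n$ and $\partial_\tau u_n$ are $|q_n|$ and $|q_n/r+\partial_rq_n/m_n|$, where $m_n=d_n-1$. So the $u_n$ are locally equicontinuous for the hyperbolic metric, and a subsequence converges locally uniformly to a map $u$ into the open disc. Moreover,
\begin{equation*}
|\partial_\tau u_n-(i/r)\partial_ru_n|\leq|\partial_rq_n|/m_n\to0\quad\text{in }L^2_{loc}.
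\end{equation*}
Thus $u$ is a holomorphic function of $r^2/2+i\tau$ in the right half-plane. The Schwarz--Pick lemma gives $2|u_r|/(1-|u|^2)\leq2/r$. By \eqref{recover}, $u_n(0,\cdot)$ is bounded in $H^2([1/2,1])$, so it converges in $C^1([1/2,1])$. This proves the upper bound.

For the lower bound, let $\rho(r)$ be the smooth radial solution of
\begin{equation*}
\Delta\rho+\omega\sinh\rho=0,\qquad\rho(0)=L>0,\qquad\omega=1/\sinh L.
\end{equation*}
Since $\rho_r^2/2+\omega\cosh\rho$ is nonincreasing, $\rho$ exists for all $r$ and $|\rho|\leq L$. The function $u=e^{-i\omega t}\tanh(\rho/2)$ solves \eqref{ueq} on $\R\times\R^d$, and $|\nabla s|=|\rho_r|$. We have
\begin{equation}\label{emden}
-r^m\rho_r(r)=\int_0^r\frac{\sinh\rho(y)}{\sinh L}\,y^m\,dy,
\end{equation}
so $|\rho_r|\leq\min(r/d,C_d/r)$. Given $R\geq1$, it follows that $\rho\geq L-1-C_d\log R$ on $[0,R]$. If $L$ is large, then $\sinh\rho/\sinh L\geq R^{-C_d}/6$ on $[0,R]$, and \eqref{emden} gives
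\begin{equation*}
C_d\geq R|\rho_r(R)|\geq R^{2-C_d}/(6d).
\end{equation*}
Since $R$ is arbitrary, $C_d\geq2$.
\end{proof}

\section{Dyadic linear and trilinear estimates}\label{dyadic}

We begin with a local decay estimate for sources that are only bounded in time.

\begin{lemma}\label{linear}
The bound \eqref{A2} holds. In particular, the integral converges in the seminorm $X_K$ when $S'=\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
By scaling we may assume $K=1$. Let $G=P_1F$, and normalize $\sup_\ell\|\la x\ra^{7/6}G(\ell)\|_2=1$. The range $\ell\leq1$ contributes $O(1)$. It suffices to show that an interval $E\subseteq[T,2T]$, $T\geq1$, contributes $O(T^{-1/6})$.

We write $G=\widetilde PG_1+\widetilde PG_2$, where $G_1=G\mathbf 1_{\{|x|\leq T/8\}}$ and $G_2=G-G_1$. Here $\widetilde P$ is a smooth multiplier supported in $\{1/4\leq|\xi|\leq4\}$ and equal to $1$ on the support of $P_1$. The contribution of $G_2$ has $L^2$ norm at most $CT\cdot T^{-7/6}$. By \eqref{kato},
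\begin{equation*}
\Big\|\int_Ee^{i\ell\Delta}\widetilde PG_1(\ell)\,d\ell\Big\|_2\lesssim\||x|G_1\|_{L^2(E\times\R^d)}\lesssim T^{1/2}.
\end{equation*}
This suffices for $|x|\geq T/8$, where the weight is $O(T^{-2/3})$. For $|x|\leq T/8$ we use that the kernel of $e^{i\ell\Delta}\widetilde P$ is $O(T^{-N})$ for every $N$ at distances at most $T/4$, by integration by parts.
\end{proof}

The trilinear estimate uses only a pointwise bound on two of the factors.

\begin{lemma}\label{trilinear}
If $\delta>0$ and $f$ is a measurable radial field with $|f|\leq\delta/|x|$, then
\begin{align}
\||x|P_K\NN(f)\|_2&\lesssim\delta^2\||x|^{-1}P_{>K/16}f\|_2,\label{tri1}\\
K^{-2}\|\la Kx\ra^{4/3}P_K\NN(f)\|_2&\lesssim\delta^2\|\la Kx\ra^{-2/3}P_{>K/16}f\|_2.\label{tri2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{trilinear}]
By scaling we may assume $K=1$. Let $f^-=P_{\leq1/16}f$ and $f^+=f-f^-$. Then $f^-$ is a smooth radial field with $|f^-|\lesssim\delta/|x|$ and Fourier support in $B_{1/8}$. By \eqref{divV}, $V(f^-)$ has Fourier support in $B_{1/4}$. Thus $P_1\NN(f^-)=0$, and $P_1\NN(f)=P_1F$ with
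\begin{equation*}
F=V(f)f^++\big(V(f)-V(f^-)\big)f^-.
\end{equation*}
Since $\big||f|^2-|f^-|^2\big|\lesssim\delta|f^+|/|x|$, the definition \eqref{defN} gives
\begin{equation*}
|x|^2|F(x)|\lesssim\delta^2\Big(|f^+(x)|+\int_1^\infty|f^+(\mu x)|\,\frac{d\mu}{\mu^2}\Big).
\end{equation*}
Let $w$ be $|x|^{-1}$ or $\la x\ra^{-2/3}$. For $\mu\geq1$ we have $w(x)\leq\mu w(\mu x)$, so $\|wf^+(\mu\,\cdot)\|_2\leq\mu^{1-d/2}\|wf^+\|_2$. Therefore
\begin{equation*}
\||x|^2wF\|_2\lesssim\delta^2\|wf^+\|_2.
\end{equation*}
In both cases the left-hand side controls $\|F\|_{L^1(B_1)}$, because $d\geq5$. The operator $P_1$ maps $L^1(B_1)$ to the Schwartz space, and is bounded on $L^2$ with any weight $\la x\ra^b$. This proves both estimates.
\end{proof}

We will combine \eqref{tri2} with the elementary bound
\begin{equation}\label{sumJ}
\|\la Kx\ra^{-2/3}P_{>K/16}f\|_2\lesssim\sum_{J\geq K/8}(J/K)^{2/3}\|f\|_{X_J}.
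\end{equation}
The exponent $4/3$ in \eqref{tri2} is larger than the exponent $7/6$ in the norm $Y_K$. For this reason the next lemma requires no smallness.

\begin{lemma}\label{regular}
If a radial field $\psi\in C([0,\infty):H^\infty)$ solves \eqref{psieq} and $|\psi|\leq C_0/|x|$, then \eqref{A3} holds for some $A$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{regular}]
For $T<\infty$ the number
\begin{equation*}
B=\sup_{0\leq t\leq T}\,\sup_KK^{d/2-1}\|\psi(t)\|_{X_K}
\end{equation*}
is finite. Let $R\geq1$. Since $|\NN(\psi)|\lesssim|x|^{-3}$, we have $|P_K\NN(\psi)|\lesssim K^3$. We use this bound for $|x|\leq R/K$, and \eqref{tri2} and \eqref{sumJ} for $|x|\geq R/K$. The result is
\begin{equation}\label{Ybound}
K^{d/2-1}\|\NN(\psi(t))\|_{Y_K}\leq C(R)+CR^{-1/6}B\quad\text{for }t\leq T.
\end{equation}
Duhamel's formula and \eqref{A2} then give
\begin{equation*}
B\leq C\|\psi(0)\|_{H^d}+C(R)+CR^{-1/6}B.
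\end{equation*}
For large $R$ this bounds $B$ independently of $T$. The bound on $\NN(\psi)$ follows from \eqref{Ybound}.
\end{proof}

\begin{lemma}\label{small}
For each $\sigma\geq1$ there is $\delta(\sigma)>0$ such that \eqref{A4} holds for all radial fields $\psi\in C([T,T']:H^\infty)$ that solve \eqref{psieq} and satisfy $|x||\psi|\leq\delta\leq\delta(\sigma)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{small}]
All the norms below are finite, by Hardy's inequality. Since $|x||\NN(\psi)|\lesssim\delta^2|x|^{-1}|\psi|$, the estimate \eqref{kato} gives \eqref{A4} with $L^2$ in place of $H^\sigma$. Let
\begin{equation*}
z_K=\|P_K\psi\|_{L^\infty_tL^2_x}+\||x|^{-1}P_K\psi\|_{L^2_{t,x}}.
\end{equation*}
By \eqref{kato} and \eqref{tri1},
\begin{equation*}
z_K\lesssim\|P_K\psi(T)\|_2+\delta^2\sum_{J\geq K/8}z_J,
\end{equation*}
and the last term alone bounds $P_K[\psi-e^{i(t-T)\Delta}\psi(T)]$ in $L^\infty_tL^2_x$. We multiply by $K^\sigma$ and take $\ell^2$ norms. The last term contributes at most $C(\sigma)\delta^2\|K^\sigma z_K\|_{\ell^2}$, which is absorbed if $\delta$ is small.
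\end{proof}

\section{A Liouville theorem}\label{liouville}

\begin{proposition}\label{rigid}
Assume $d\geq\max(9,2C_0^2)$. If $\delta_0=\delta_0(d)$ is small enough, then every radial field $\Psi\in C(\R:H^1_{loc})$ with the properties (i), (ii), (iii) of section \ref{proof} vanishes identically.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{rigid}]
We show first that $\Psi$ decays in $x$, then that it is bounded in $L^2$, and finally that its $L^2$ norm is zero.

{\bf Step 1:} decay in space. Let $c_K=\sup_t\|\Psi(t)\|_{X_K}$, so $c_K\leq AK^{1-d/2}$. Let $\Psi'=\Psi\mathbf 1_{\{|x|>2\}}$. By \eqref{defN}, the difference $\NN(\Psi)-\NN(\Psi')$ is supported in $B_2$ and is $O(|x|^{-3})$. For $K\leq1$ its $Y_K$ norm is therefore $O(K^{d/2-2})$. Also $\|\Psi-\Psi'\|_2\lesssim1$. We apply \eqref{A2} to \eqref{noin}, and then \eqref{tri2} to $\Psi'$ and \eqref{sumJ} to $\Psi$. This gives
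\begin{equation}\label{rec}
c_K\leq C+C\delta_0^2\sum_{J\geq K/8}(J/K)^{2/3}c_J\quad\text{for }K\leq1,
\end{equation}
where $C$ depends only on $d$.

For $\epsilon\in(0,1)$ let $w_K=\min(K^{3/4},K^{d/2}/\epsilon)$. Then $B=\sup_Kw_Kc_K$ is finite, and $w_Kc_K\leq A$ for $K\geq1$. We have $w_K/w_J\lesssim(K/J)^{3/4}$ for $J\geq K/8$, uniformly in $\epsilon$. Since $3/4>2/3$, \eqref{rec} gives $B\leq A+C+C\delta_0^2B$. We fix $\delta_0$ so that $C\delta_0^2\leq1/2$, and let $\epsilon\to0$. From now on constants may depend on $A$. We have shown that
\begin{equation*}
c_K\lesssim\min(K^{-3/4},K^{1-d/2}).
\end{equation*}
Since $\|P_{\leq K}\Psi\|_\infty\lesssim K$, we have $\Psi=\sum_KP_K\Psi$. Summing \eqref{bern} gives
\begin{equation}\label{growth}
\sup_t\|\Psi(t)\|_{H^2(B_R)}\lesssim R^{3/4}\quad\text{for }R\geq1.
\end{equation}
We combine this with $|\Psi|\leq C_0/|x|$ on dyadic annuli, and use $d\geq9$ near the origin. Uniformly in $t$,
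\begin{equation}\label{tight}
\|\Psi(t)\|_4+\|\Psi(t)\|_8\lesssim1,\qquad\int_{|x|\geq R}|\Psi(t)|^4\,dx\lesssim R^{-1/2}.
\end{equation}

{\bf Step 2:} an $L^2$ bound. Let $V=V(\Psi)$, $F=V\Psi$, and $h(t)=\|\Psi(t)\|_4$. By \eqref{tight},
\begin{equation*}
\|V(t)\|_2+\|V(t)\|_4\lesssim1,\qquad\|F(t)\|_{4/3}+\|F(t)\|_2\lesssim h(t).
\end{equation*}
For $a\in\R$ and $t\geq a+1$ define
\begin{equation*}
\Psi_a(t)=-i\int_a^te^{i(t-t')\Delta}F(t')\,dt',\qquad G_a(t)=-i\int_{-\infty}^ae^{i(t-t')\Delta}F(t')\,dt'.
\end{equation*}
The first integral converges in $L^2$. The second converges in $L^4$, by the dispersive estimate, and
\begin{equation}\label{Ga}
\|G_a(t)\|_4\lesssim\int_{-\infty}^a(t-t')^{-d/4}h(t')\,dt'.
\end{equation}
By \eqref{noin}, every $P_K$ annihilates $\Psi-\Psi_a-G_a\in L^2+L^4$. Hence $\Psi=\Psi_a+G_a$.

The function $\Psi_a$ solves $(i\partial_t+\Delta)\Psi_a=F=V\Psi_a+VG_a$, and both $F$ and $VG_a$ are bounded in $L^2$. Since $V$ is real,
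\begin{equation*}
\frac d{dt}\|\Psi_a\|_2^2=2\Im\int\overline{\Psi_a}\cdot VG_a\,dx\lesssim\|\Psi_a\|_2\|G_a\|_4.
\end{equation*}
Also $\|\Psi_a(a+1)\|_2\lesssim\int_a^{a+1}h$. Using \eqref{Ga}, we obtain for all $t\geq a+1$
\begin{equation*}
\|\Psi_a(t)\|_2\lesssim\beta(a):=\int_{-\infty}^1\la\ell\ra^{1-d/4}h(a+\ell)\,d\ell.
\end{equation*}
The kernel is integrable because $d\geq9$. For fixed $t$, $G_a(t)\to0$ in $L^4$ as $a\to-\infty$. Therefore
\begin{equation}\label{L2}
\sup_t\|\Psi(t)\|_2\lesssim\liminf_{a\to-\infty}\beta(a)<\infty.
\end{equation}

{\bf Step 3:} the Morawetz estimate. Let $q$ denote the radial profile of $\Psi$. For $g=r^m$ the integrand on the right-hand side of \eqref{momq} is
\begin{equation}\label{positive}
\Big(\frac{m(m+2)}2-\frac{3m}4r^2|q|^2\Big)|q|^2r^{m-3}\geq|q|^2r^{m-3},
\end{equation}
since $r^2|q|^2\leq C_0^2\leq d/2$. This is where we need $C_0$ to be independent of $d$.

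We apply (iii) with $g=r^m\chi(r/R)$ and $R\geq1$, where $0\leq\chi\leq1$, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[2,\infty)$. By \eqref{growth}, \eqref{L2}, and an integration by parts,
\begin{equation*}
\|\nabla\Psi\|_{L^2(B_{2R})}^2\lesssim\|\Psi\|_2\|\Psi\|_{H^2(B_{4R})}\lesssim R^{3/4}.
\end{equation*}
Thus $\int gp\,dr=O(R^{3/8})$. The terms in \eqref{momq} that contain derivatives of $\chi$ are bounded by
\begin{equation*}
C\int_{R\leq|x|\leq2R}\big(R^{-1}|\nabla\Psi|^2+R^{-3}|\Psi|^2\big)\,dx\lesssim R^{-1/4}.
\end{equation*}
We integrate over $t\in[-2R,-R]$ and use \eqref{positive}, to get
\begin{equation*}
\int_{-2R}^{-R}\int_{B_R}\frac{|\Psi|^2}{|x|^3}\,dx\,dt\lesssim R^{3/4}.
\end{equation*}

So $[-2R,-R]$ contains an interval of length $R^{1/8}$ on which this integral is $O(R^{-1/8})$. Let $a_R$ be its midpoint. For fixed $\rho\geq1$ we have $|\Psi|^4\leq C_0^2\rho\,|\Psi|^2/|x|^3$ on $B_\rho$. Together with \eqref{tight}, this shows that $h(a_R+\cdot)\to0$ in $L^4_{loc}(\R)$ as $R\to\infty$. Since $h$ is bounded, $\beta(a_R)\to0$. Since $a_R\to-\infty$, the bound \eqref{L2} gives $\Psi=0$.
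\end{proof}

\begin{thebibliography}{99}

\bibitem{Ah} L. V. Ahlfors, An extension of Schwarz's lemma, Trans. Amer. Math. Soc. 43 (1938), 359--364.

\bibitem{Be} I. Bejenaru, Global results for Schr\"odinger maps in dimensions $n\geq3$, Comm. Partial Differential Equations 33 (2008), 451--477.

\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig, and D. Tataru, Global Schr\"odinger maps in dimensions $d\geq2$: small data in the critical Sobolev spaces, Ann. of Math. 173 (2011), 1443--1506.

\bibitem{BIKT2} I. Bejenaru, A. D. Ionescu, C. E. Kenig, and D. Tataru, Equivariant Schr\"odinger maps in two spatial dimensions: the $\HH^2$ target, arXiv:1212.2566.

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, and J. Shi, Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five, arXiv:2609.23685.

\bibitem{ChShUh} N.-H. Chang, J. Shatah, and K. Uhlenbeck, Schr\"odinger maps, Comm. Pure Appl. Math. 53 (2000), 590--602.

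\bibitem{Di} Q. Ding, Explicit blowing-up solutions to the Schr\"odinger maps from $\R^2$ to the hyperbolic 2-space $\HH^2$, arXiv:math/0312028.

\bibitem{DiWa} W. Ding and Y. Wang, Local Schr\"odinger flow into K\"ahler manifolds, Sci. China Ser. A 44 (2001), 1446--1464.

\bibitem{DoSm} B. Dodson and P. Smith, A controlling norm for energy-critical Schr\"odinger maps, arXiv:1302.3879.

\bibitem{DKM} T. Duyckaerts, C. E. Kenig, and F. Merle, Scattering for radial, bounded solutions of focusing supercritical wave equations, arXiv:1208.2158.

\bibitem{GuKo} S. Gustafson and E. Koo, Global well-posedness for 2D radial Schr\"odinger maps into the sphere, arXiv:1105.5659.

\bibitem{IoKe} A. D. Ionescu and C. E. Kenig, Low-regularity Schr\"odinger maps, II: global well-posedness in dimensions $d\geq3$, Comm. Math. Phys. 271 (2007), 523--559.

\bibitem{KaYa} T. Kato and K. Yajima, Some examples of smooth operators and the associated smoothing effect, Rev. Math. Phys. 1 (1989), 481--496.

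\bibitem{KLPST} C. E. Kenig, T. Lamm, D. Pollack, G. Staffilani, and T. Toro, The Cauchy problem for Schr\"odinger flows into K\"ahler manifolds, arXiv:0911.3141.

\bibitem{KeMe} C. E. Kenig and F. Merle, Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications, arXiv:0810.4834.

\bibitem{KiVi} R. Killip and M. Visan, Energy-supercritical NLS: critical $\dot H^s$-bounds imply scattering, arXiv:0812.2084.

\bibitem{Mc} H. McGahagan, An approximation scheme for Schr\"odinger maps, Comm. Partial Differential Equations 32 (2007), 375--400.

\bibitem{MRR} F. Merle, P. Rapha\"el, and I. Rodnianski, Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem, Invent. Math. 193 (2013), 249--365.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, Invent. Math. 227 (2022), 247--413.

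\bibitem{MiPo} E. Mitidieri and S. I. Pohozaev, A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities, Proc. Steklov Inst. Math. 234 (2001).

\bibitem{Pe} G. Perelman, Blow up dynamics for equivariant critical Schr\"odinger maps, Comm. Math. Phys. 330 (2014), 69--105.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I, Duke Math. J. 139 (2007), 555--579.

\end{thebibliography}

\end{document}
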